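\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\H{\mathcal H}
\def\e{\varepsilon}

\begin{document}

\title[Finiteness theorems for one-dimensional Brakke flows]{Finiteness theorems for the singularities\\ of one-dimensional Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-shrinking planar network whose edges meet at angles of 60 or 120 degrees has at most $N_0$ edges, where $N_0$ is an absolute constant. Under any bound on the multiplicities, such networks fall into finitely many deformation classes and have finitely many Gaussian densities. The results apply to all regular shrinkers of the network flow, and to all tangent flows of the Brakke flows that Kim and Tonegawa constructed from general initial data.
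\end{abstract}

\maketitle

\section{Introduction}

A planar network moves by curvature if each of its curves has normal velocity equal to its curvature and the curves stay in balance at the junctions. This is the one-dimensional case of the mean curvature flow, and since Mullins \cite{Mul} it has been the standard model of grain growth in a thin polycrystal. Smooth solutions break down when edges shrink to points or grains disappear. The Brakke flow \cite{Bra} is a weak notion of solution which continues through such events.

Kim and Tonegawa \cite{KT1} constructed a global Brakke flow from any closed countably $1$-rectifiable set whose complement is disconnected and whose length grows at most exponentially. In \cite{KT2} they proved the following: {\it at almost every time, this flow and each of its tangent flows are made locally of finitely many $W^{2,2}$ curves, and the angles at the junctions are 0, 60 or 120 degrees.} For static tangent flows this leaves only a short list of possible supports. The other tangent flows shrink homothetically, and they describe how grains disappear. For them the theorem is a purely local statement. It does not limit the number of grains that collapse together, their shapes, or the density at the point of collapse. The same question arises in the classical theory, where the singularities are modelled on the so-called regular shrinkers. Are there only finitely many ways in which grains can disappear, or does a more complicated network allow more complicated singularities?

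The present paper shows that the list is finite up to deformation. We consider all self-shrinking networks with angles of 60 or 120 degrees. We first prove that {\it the number of edges of such a network is bounded by an absolute constant} (Theorem \ref{main1}). No assumption is made on multiplicity, entropy, connectedness or behavior at infinity. We then prove that {\it if the multiplicities are bounded, there are only finitely many such networks up to deformation, and only finitely many Gaussian densities} (Theorem \ref{main2}). In particular, regular shrinkers have finitely many topological types and finitely many densities. For the flow of \cite{KT1}, every tangent flow has bounded complexity and the Gaussian density takes values in a universal discrete set (Theorem \ref{main3}). For a smooth flow of regular networks, every tangent flow that is not a cone belongs to one universal finite list of deformation classes, and the multiplicity-one hypothesis of \cite{MNPS} is not needed (Theorem \ref{main4}).

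We should say what is not proved. We do not show that each deformation class consists of the rotations of a single network, so the finiteness of regular shrinkers up to rotation remains open. Nor do we settle the conjecture of \cite{KT2} that some flow from general initial data has only triple junctions at almost every time. See Section \ref{Final}.

We mention the closest earlier work. Abresch and Langer \cite{AL} classified the closed shrinking curves, and their first integral is used throughout this paper. Regular shrinkers with one bounded grain were studied by Chen and Guo \cite{CG}, and the lens and the fish also by Schn\"urer et al.\ \cite{Lens}. Baldi, Haus and Mantegazza \cite{BHM1,BHM2} classified those with at most two triple junctions, and Chang and Lue \cite{CL} those with two bounded grains. Ilmanen, Neves and Schulze \cite{INS} showed that the line and the standard triod are the only ones with density below that of the circle. Many more examples were found numerically by H\"attenschweiler and Ilmanen; see \cite{Hat} and the appendix of \cite{MNPS}. The questions of finiteness and of bounded complexity are raised in these two references. The classification results above assume a small number of junctions or grains, or a small density. To our knowledge, no bound valid for all shrinkers was known.

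Next we describe the idea of the proof. The edges of a shrinker are geodesics of the metric $e^{-|z|^2}|dz|^2$, which has positive curvature. On the round sphere, the Gauss--Bonnet theorem alone bounds the number of faces of a geodesic net with angles of 120 degrees, and this underlies the classification of soap film cones in \cite{Tay}. In our case it shows that each bounded grain has area at least $\pi/6$ and at most five corners. This is not enough, because the total curvature of the metric is infinite. A grain can be a long thin finger whose area lies far from the origin, and the whole proof is about such fingers.

There are three steps. First, a thin finger cannot come close to the origin, because its two sides would focus and cross. This bounds the part of the network in a fixed disc. Second, a grain far from the origin needs many more corners at its inner end than it can have at its outer end. A discharging argument then bounds the rest of the network. Third, we show that fingers cannot be arbitrarily long. A long finger exerts an exponentially small force on the central part of the network, and all these forces have the same sign. The curve selection lemma and the \L{}ojasiewicz inequality show that the central part cannot balance them. After this step, the networks of a given type form a bounded subanalytic set, and finiteness follows. One device is borrowed from \cite[Theorem 5.7, Step 5]{KT2}: junctions in a thin region are excluded by following edges that run across it.

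The paper is organized as follows. Section \ref{Main} states the results, and Section \ref{Pre} collects the basic identities. Section \ref{Small} contains the first step. Section \ref{Large} contains the other two steps and the proof of Theorem \ref{main1}. The remaining theorems are proved in Section \ref{Pr}, and Section \ref{Final} gives some comments.

\section{Main results}\label{Main}

We write $B_r$ and $U_r$ for the closed and open discs of radius $r$ centered at the origin, and $|\Omega|$ for the area of $\Omega\subset\R^2$. The family $\sqrt{-2t}\,\gamma$, $t<0$, moves by curvature if and only if the curve $\gamma$ satisfies
\begin{equation}\label{shr}
\vec k=-z^\perp ,
\end{equation}
where $\vec k$ is the curvature vector and $z^\perp$ is the normal part of the position vector.

\begin{defi}
A non-empty closed set $\Gamma\subset\R^2$ is a {\it shrinking net} if each $z\in\Gamma$ has a neighborhood in which $\Gamma$ is one of the following:
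\begin{itemize}
\item[(a)] a smooth embedded arc which passes through $z$ and satisfies \eqref{shr};
\item[(b)] a union of smooth arcs which start at $z$, are otherwise disjoint and satisfy \eqref{shr}, such that any two consecutive arcs form an angle of 60 or 120 degrees.
\end{itemize}
Points of type (b) are {\it vertices}. The components of the rest of $\Gamma$ are {\it edges}, and the components of $\R^2\setminus\Gamma$ are {\it grains}. An edge is {\it radial} if it lies in a line through the origin, and {\it curved} otherwise.

A shrinking net is {\it weighted} if each edge $e$ carries a weight $\theta_e\in\N$ and $\sum\theta_e\tau_e=0$ at each vertex, where the $\tau_e$ are the unit tangents leaving the vertex. Its {\it Gaussian density} is
\[
\Theta(\Gamma):=\frac1{\sqrt{2\pi}}\sum_e\theta_e\int_e e^{-|z|^2/2}\,d\H^1 .
\]
\end{defi}

A vertex has between three and six edges. A {\it regular shrinker} is a shrinking net with only triple junctions and with all weights equal to $1$. A net without curved edges is a line or a union of half-lines from the origin, and we call it a {\it cone}. Our first theorem does not involve weights.

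\begin{thm}\label{main1}
There is an absolute constant $N_0$ such that every shrinking net has at most $N_0$ vertices, at most $N_0$ edges and at most $N_0$ grains.
\end{thm}

Two weighted shrinking nets are in the same {\it deformation class} if they are joined by a path of weighted shrinking nets along which the graph and the weights are fixed and each edge varies continuously in $C^1_{loc}$. A rotation is an example of such a path.

\begin{thm}\label{main2}
Let $\nu\in\N$, and consider the weighted shrinking nets with all weights at most $\nu$.
\begin{enumerate}
\item There is $R_\nu$, depending only on $\nu$, such that all their vertices and curved edges lie in $B_{R_\nu}$.
\item They form finitely many deformation classes.
\item Their Gaussian densities form a finite set.
\end{enumerate}
In particular, these statements hold for the regular shrinkers.
\end{thm}

Let $\mathcal D$ be the set of Gaussian densities of all weighted shrinking nets. We refer to \cite{Ton,Wh} for tangent flows and for the Gaussian density of a Brakke flow.

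\begin{thm}\label{main3}
The set $\mathcal D\cap[0,\Lambda]$ is finite for every $\Lambda$. Let $\{V_t\}_{t\ge0}$ be a Brakke flow in $\R^2$ obtained in \cite{KT1}. Then each non-zero tangent flow at a point of $\R^2\times(0,\infty)$ is equal to $\sqrt{-2t}\,\Gamma$ for $t<0$, where $\Gamma$ is a weighted shrinking net with at most $N_0$ edges. The Gaussian density of the flow takes values in $\mathcal D\cup\{0\}$, and it takes only finitely many values on each compact subset of $\R^2\times(0,\infty)$.
\end{thm}

For classical solutions the weights can be bounded as well.

\begin{thm}\label{main4}
Let $\{\Gamma_t\}_{0\le t<T}$, $T<\infty$, be a smooth curvature flow of a compact network with triple junctions of 120 degrees, possibly with fixed endpoints. Suppose that $z_0$ is not an endpoint. Then each non-zero tangent flow at $(z_0,T)$ is equal to $\sqrt{-2t}\,\Gamma$ for $t<0$, where $\Gamma$ is a weighted shrinking net. Either $\Gamma$ is a cone, or all its weights are at most $2$. In the latter case, the deformation class of $\Gamma$ and the Gaussian density at $(z_0,T)$ belong to finite lists that do not depend on the flow.
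\end{thm}

\section{Preliminaries}\label{Pre}

Throughout Sections \ref{Pre}--\ref{Large}, $\Gamma$ is a shrinking net. By definition it is locally finite.

\subsection{Basic definitions and lemmas}
We use polar coordinates $(r,\varphi)$ and set
\[
h(r):=re^{-r^2/2}.
\]
This function increases on $[0,1]$ and decreases on $[1,\infty)$. On an oriented edge with unit tangent $\tau$, let $\psi$ be the angle from the outward radial direction to $\tau$, and let $k$ be the signed curvature. Equation \eqref{shr} reads $k=r\sin\psi$. With respect to arc length we have $r'=\cos\psi$ and $\varphi'=r^{-1}\sin\psi$, so
\begin{equation}\label{ode}
k\,ds=r^2\,d\varphi,\qquad d\psi=(r^2-1)\,d\varphi .
\end{equation}
It follows that
\begin{equation}\label{clair}
c:=h(r)\sin\psi=e^{-|z|^2/2}\,z\times\tau
\end{equation}
is constant along the edge. The radial edges are those with $c=0$. A curved edge lies in the compact annulus $\{h(r)\ge|c|\}$. Unless stated otherwise we orient it counterclockwise, so that $\psi\in(0,\pi)$ and $c>0$. Its left side then faces the origin, and we call this the {\it inner side}.

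A {\it corner} of a grain is one of its sectors at a vertex. The {\it order} of a corner is $1$ if its angle is 120 degrees and $2$ if its angle is 60 degrees. The exterior angle is thus $\pi/3$ times the order. We write $m(U)$ for the total order of the corners of a grain, or of a part $U$ of a grain. Boundaries are traversed with the region on the left, and an edge with the same grain on both sides is counted twice.

A point $z\ne0$ of the closure of an edge is an {\it oblique point} of that edge if $|\sin\psi|\ge1/2$ there. The angle condition gives two facts about a vertex $v\neq0$.
\begin{itemize}
\item[(O1)] Some edge leaves $v$ with $\psi\in[\pi/6,5\pi/6]$.
\item[(O2)] For each corner at $v$, the point $v$ is oblique for at least one of the two sides.
\end{itemize}

Let $\Omega$ be a bounded grain. We call $r>0$ {\it regular} if $\partial B_r$ is transversal to $\partial\Omega$ and contains no corner of $\Omega$. All but finitely many radii are regular. At each point where $\partial\Omega$ crosses $\partial B_r$, define the {\it tilt} $\vartheta\in(-\pi/2,\pi/2)$ by $\sin\vartheta=\pm|\sin\psi|$, with the plus sign if $\Omega$ lies on the inner side of the edge. If an arc of $\Omega\cap\partial B_r$ has angular length $\omega(r)$ and tilts $\vartheta$, $\tilde\vartheta$ at its ends, then
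\begin{equation}\label{width}
\omega'(r)=-r^{-1}(\tan\vartheta+\tan\tilde\vartheta).
\end{equation}

The first part of the next lemma is the von Neumann--Mullins law \cite{Mul} for a shrinker.

\begin{lem}\label{GB}
Let $\Omega$ be a bounded grain.
\begin{enumerate}
\item $\Omega$ is simply connected and $2|\Omega|=(6-m(\Omega))\pi/3$. In particular, $m(\Omega)\le5$, $\pi/6\le|\Omega|\le\pi$, and $\Omega$ has at most five edges.
\item Let $r$ be regular, and let $U$ be a component of $\Omega\cap U_r$. Suppose that $\partial U$ contains $q$ arcs of $\Omega\cap\partial B_r$, of total angular length $\omega$. Then
\begin{equation}\label{gb}
2|U|+(1-r^2)\omega+q\pi-\sum\vartheta+\frac\pi3m(U)=2\pi ,
\end{equation}
where the sum is over the $2q$ endpoints of the arcs.
\end{enumerate}
\end{lem}

\begin{proof}
The integral of $r^2d\varphi$ over the boundary of a region is twice its area. By \eqref{ode} and the Gauss--Bonnet theorem, $2|\Omega|+m(\Omega)\pi/3=2\pi\chi(\Omega)$. The left-hand side is positive, so $\chi(\Omega)=1$ and (1) follows. In (2), $U$ is simply connected. The total curvature of its edges is $2|U|-r^2\omega$, and that of its circular arcs is $\omega$. The exterior angle at each endpoint of an arc is $\pi/2-\vartheta$. These quantities and the exterior angles at the corners add up to $2\pi$.
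\end{proof}

\subsection{The roof of a grain}
A curved edge is a {\it roof edge} of the grain on its inner side. Two roof edges of $\Omega$ are {\it consecutive} if they are the sides of a corner of $\Omega$ whose interior contains the inward radial direction. At such a corner, $\psi$ jumps up by $\pi/3$ or $2\pi/3$.

\begin{lem}\label{roof}
Suppose that a grain $\Omega$ has a roof edge. Then $\Omega$ is bounded, and its roof edges form a single chain $\gamma$ of consecutive edges, which may be closed. The outward radial ray from any point of $\Omega\setminus\{0\}$ first meets $\Gamma$ at a point of $\gamma$.
\end{lem}

\begin{proof}
The roof edges split into maximal chains. In $\{r>1\}$, $\psi$ increases along the edges and stays in $(0,\pi)$. So a part of a chain that stays in $\{r>1\}$ has at most two corners. Only finitely many edges meet $B_1$, so each chain is finite and has compact closure.

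For a chain $\gamma$, let $W_\gamma$ be the set of points of $\Omega\setminus\{0\}$ whose outward ray first meets $\Gamma$ in the interior of an edge of $\gamma$, or at a corner between two consecutive edges of $\gamma$. This set is open and non-empty. Since all corners are less than 180 degrees, every point of $\Omega\setminus\{0\}$ whose ray meets $\Gamma$ belongs to exactly one such set. If $z\in\Omega\setminus\{0\}$ is a limit of points of $W_\gamma$, then its ray meets the closure of $\gamma$. Hence $z\in W_{\gamma'}$ for some $\gamma'$, and $\gamma'=\gamma$ by openness. Thus $W_\gamma$ is open and closed in the connected set $\Omega\setminus\{0\}$, which proves the lemma.
\end{proof}

We call $\gamma$ the {\it roof} of $\Omega$. The following is immediate from \eqref{ode}, \eqref{clair} and the sign of the jumps of $\psi$.

\begin{lem}\label{mono}
Along a connected part of a roof contained in $\{r>1\}$, the angle $\psi$ is strictly increasing and $\int(r^2-1)\,d\varphi\le\pi$. The radius first increases and then decreases, and either phase may be absent. The constant $c$ is non-decreasing from edge to edge while the radius increases, and non-increasing while it decreases.
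\end{lem}

\section{Behavior in a bounded region}\label{Small}

The purpose of this section is to prove the following.

\begin{prop}\label{core}
There is an absolute constant $n_0$ such that $B_{12}$ contains at most $n_0$ vertices, and meets the closures of at most $n_0$ edges and at most $n_0$ grains.
\end{prop}

Let $\mathcal G$ be the set of grains whose roof has an oblique point in $B_{12}$. They are bounded by Lemma \ref{roof}, and the main task is to count them.

We fix some absolute constants. Put $\rho_i:=100^{-i}$ and $a:=\rho_6/2$. Choose $L>12$ so that
\begin{equation}\label{Ldef}
\frac{h(\rho_6)}6\int_1^L\frac{dr}{r\,h(r)}>1 .
\end{equation}
Let $A:=\{a\le r\le L+1\}$ and $c_1:=1+4\log((L+1)/a)$. Choose $\eta\in(0,1/10)$ so that
\begin{equation}\label{etadef}
c_1\eta\,(L+1)^2\le\frac\pi{12},\qquad 4c_1\eta<\log\frac{L+1}L .
\end{equation}
Finally, put $\e:=\eta\min_{[a,L+1]}h$, and define $R>L+1$ by $h(R)=\e$.

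A {\it long arc} is a subarc of an edge with $|c|\le\e$ that lies in $A$ and joins the two boundary circles of $A$. On a long arc we have $|\sin\psi|\le\eta$. It is therefore a graph over $r$, along which $\varphi$ varies by at most $2\eta\log((L+1)/a)$.

\begin{lem}\label{long}
If $\Omega\in\mathcal G$ is not contained in $B_R$, then its roof contains a long arc.
\end{lem}

\begin{proof}
The roof contains an oblique point $z_1\in B_{12}$ and, by Lemma \ref{roof}, a point $z_2\notin B_R$. After a reflection if necessary, $z_2$ comes after $z_1$. Let $y$ be the last point between them with $|y|=12$. By Lemma \ref{mono}, the radius increases from $y$ until it first reaches $R$. On this part of the roof, $\psi\le\pi/2$ and $c\le h(R)=\e$.

Let $e$ be the roof edge on which the roof leaves $y$. Follow $e$ in both directions in the annulus $A':=\{h(r)>2\e\}$, which contains $A$. There $\sin\psi<1/2$, so $\psi<\pi/6$ by continuity.

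Going forward, $e$ cannot end in $A'$. Otherwise the next roof edge would start with $\psi\in[\pi/3,\pi/2]$ and would have $c>\e$. Going backward, $e$ cannot begin at a corner of the roof in $A'$, because $\psi>\pi/3$ just after such a corner. Nor can it reach the oblique point $z_1$ in $A'$. Since $z_1$ does not come after $y$, the edge $e$ crosses all of $A'$.
\end{proof}

The next lemma says that a grain which reaches from near the origin to far away cannot be thin.

\begin{lem}\label{thin}
Let $\sigma$ be a long arc in the roof of a grain $\Omega$. Then no other long arc crosses the unit circle within angular distance $\eta$ of $\sigma$ on the side where $\Omega$ lies.
\end{lem}

\begin{proof}
Suppose that $\sigma'$ is such an arc. The region $S\subset A$ between $\sigma$ and $\sigma'$ lies in a sector of angle $c_1\eta$.

{\bf Step 1: there is no oblique point in $S\cap\{\rho_6\le r\le L\}$.}
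Starting from such a point, move along $\Gamma$ in the direction of increasing $\varphi$. At each vertex, continue along an edge given by (O1). As long as the path stays in $S$, \eqref{ode} and \eqref{etadef} show that $\psi$ changes by at most $\pi/12$ on each edge. So $\psi\in[\pi/12,11\pi/12]$, and $|d\log r/d\varphi|=|\cot\psi|<4$. By \eqref{etadef}, the path cannot reach $\partial A$ while it is in $S$. It must therefore reach $\sigma$ or $\sigma'$. This is impossible, since these arcs contain no vertex and have $|\sin\psi|<\sin(\pi/12)$.

Hence $S\cap\{\rho_6\le r\le L\}$ contains no vertex, and $\Gamma$ consists there of disjoint graphs over $r\in[\rho_6,L]$. Let $\tilde\sigma$ be the one next to $\sigma$. The region between $\sigma$ and $\tilde\sigma$ belongs to $\Omega$. Denote its angular width by $\omega(r)\in(0,c_1\eta]$, and the tilts of its sides by $\vartheta(r)$ and $\tilde\vartheta(r)$.

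{\bf Step 2: the two sides converge at some small radius.}
The grain $\Omega$ is bounded, so it has at most five edges. Choose $i\in\{1,\dots,6\}$ such that none of them has $|c|\in(\rho_{i+1},\rho_i]$, and put $\rho:=\rho_i$. An edge that meets $B_\rho$ has $|c|\le\rho$. So every edge of $\Omega$ that meets $B_\rho$ has $|c|\le\rho/100$. By (O2), $\rho$ is regular, and all tilts on $\partial B_\rho$ are at most $1/50$ in absolute value. We claim that
\begin{equation}\label{conv}
\vartheta(\rho)+\tilde\vartheta(\rho)\ge\frac13\,\omega(\rho).
\end{equation}

Apply \eqref{gb} to the component $U$ of $\Omega\cap U_\rho$ adjacent to the arc between $\sigma$ and $\tilde\sigma$. Each of its $q$ arcs contributes at least $\pi-1/25$ to the left-hand side. Hence either $q=1$, or $q=2$ and $m(U)=0$.

If $q=1$, then
\[
2|U|+(1-\rho^2)\omega(\rho)-\vartheta(\rho)-\tilde\vartheta(\rho)=(3-m(U))\frac\pi3 .
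\]
The left-hand side is less than $\pi/3$ in absolute value. So it vanishes, and \eqref{conv} follows.

If $q=2$, then $U$ is bounded by the two circular arcs and by two pieces of edges, which continue $\sigma$ and $\tilde\sigma$. By \eqref{clair}, each piece has the same tilt at its two ends. So \eqref{gb} gives $2(\vartheta(\rho)+\tilde\vartheta(\rho))\ge(1-\rho^2)\omega(\rho)$, and \eqref{conv} follows again.

{\bf Step 3: the two sides cross.}
By \eqref{clair}, $b:=h(r)(\sin\vartheta(r)+\sin\tilde\vartheta(r))$ is constant on $[\rho,L]$. By \eqref{conv}, $b\ge h(\rho)\omega(\rho)/6>0$. The function $s\mapsto\tan(\arcsin s)$ is odd and has derivative at least $1$, so $\tan\vartheta+\tan\tilde\vartheta\ge b/h(r)$. Now \eqref{width} and \eqref{Ldef} give
\[
\omega(L)\le\omega(\rho)\Big(1-\frac{h(\rho)}6\int_\rho^L\frac{dr}{r\,h(r)}\Big)<0,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
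By Lemma \ref{GB}, at most $6R^2$ grains are contained in $B_R$. By Lemma \ref{thin}, at most $2\pi/\eta$ long roof arcs have their grain on the counterclockwise side, and the same holds for the clockwise side. Lemma \ref{long} then gives $\#\mathcal G\le n_1:=6R^2+4\pi/\eta$.

By (O1), each vertex in $B_{12}\setminus\{0\}$ is a corner of a grain in $\mathcal G$. So $B_{12}$ contains at most $5n_1+1$ vertices, and at most $6(5n_1+1)$ edges have an endpoint in $B_{12}$.

Any other edge that meets $B_{12}$ has an interior point closest to the origin. This point is the origin, or else $\psi=\pi/2$ there and the edge is a roof edge of a grain in $\mathcal G$. There are at most $5n_1+1$ such edges. Finally, a grain whose closure meets $B_{12}$ either contains $B_{12}$ or is adjacent to one of the edges just counted. We may take $n_0:=70n_1+15$.
\end{proof}

\section{Behavior at larger scales}\label{Large}

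\subsection{The number of vertices}
A corner at a vertex $v\neq0$ is {\it upper} if its interior contains a direction with $|\psi|<\pi/6$, and {\it lower} otherwise. Let $u(v)$ and $l(v)$ be the total orders of the upper and lower corners at $v$.

\begin{lem}\label{vertex}
We have $l(v)\ge1$ and $u(v)\le2\,l(v)$. Each lower corner has a side which is a roof edge of its grain and for which $v$ is oblique.
\end{lem}

\begin{proof}
At most one edge leaves $v$ with $|\psi|<\pi/6$, so there are at most two upper corners. If $v$ has $d$ edges, then $u(v)+l(v)=3d-6$. For $d=3$, all corners have order $1$, so $u\le2$ and $l\ge1$. For $d\ge4$, we have $u\le4$ and $l\ge2$.

A lower corner occupies an interval of directions $[\alpha,\beta]\subset[\pi/6,11\pi/6]$ with $\beta-\alpha\ge\pi/3$. If $\alpha\le5\pi/6$, the side with $\psi=\alpha$ has the stated property. Otherwise $\beta>7\pi/6$, and the side with $\psi=\beta$ has it.
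\end{proof}

For a grain far from the origin, the ratio between upper and lower corners is larger than at any vertex.

\begin{lem}\label{far}
Suppose that a grain $\Omega$ has a lower corner and that its closure is disjoint from $B_{12}$. Then $\Omega$ has exactly one lower corner, and this corner has order $1$. The upper corners of $\Omega$ have total order $4$, and they are all closer to the origin than the lower one.
\end{lem}

\begin{proof}
By Lemmas \ref{vertex} and \ref{roof}, $\Omega$ is bounded and has a roof $\gamma$. Let $r_0>12$ and $r_1$ be the minimum and maximum of $r$ on $\overline\Omega$, and let $s$ be the least radius of a lower corner. Since $m(\Omega)\le5$, it suffices to prove that the corners of $\Omega$ in $U_s$ have total order at least $4$. Suppose that their total order is at most $3$. We show that $|\Omega|$ is then too small. We use the inequality
\begin{equation}\label{hdec}
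h(r')\le e^{-(r'^2-r^2)/4}\,h(r)\qquad\text{for }r'\ge r\ge\sqrt2 .
\end{equation}

{\bf Step 1: the area outside $U_s$.}
By Lemma \ref{vertex}, $\gamma$ has an oblique point at radius $s$. By the monotonicity of $c$ in Lemma \ref{mono}, $h(r_1)\ge h(s)/2$. So $r_1^2-s^2\le4\log2<3$ by \eqref{hdec}. Lemma \ref{mono} also gives $\int_\gamma d\varphi\le\pi/(r_0^2-1)$. Since $\Omega$ lies under its roof,
\begin{equation}\label{out}
2|\Omega\setminus U_s|\le\frac{3\pi}{r_0^2-1}.
\end{equation}

{\bf Step 2: the width of $\Omega$.}
Let $r\in(r_0,s)$ be regular. Suppose that $\Omega\cap\partial B_r$ has $q\ge1$ arcs, of total angular length $\omega(r)$. Let $T(r):=\sum|\vartheta|$, summed over their endpoints.

By Lemma \ref{mono}, the part of $\gamma$ outside $B_r$ is connected. By Lemma \ref{roof}, so is $\Omega\setminus B_r$. The $q$ arcs cut the simply connected set $\Omega$ into $q+1$ pieces, so $\Omega\cap U_r$ has $q$ components. We add up \eqref{gb} over these components and use $m(\Omega\cap U_r)\le3$:
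\begin{equation}\label{w1}
(r^2-1)\omega(r)-2|\Omega\cap U_r|=\frac\pi3m(\Omega\cap U_r)-q\pi-\sum\vartheta\le T(r).
\end{equation}

The outward ray from a point of $\Omega\cap U_r$ leaves this set through one of the arcs or through $\gamma\cap U_r$. Therefore
\[
2|\Omega\cap U_r|\le(r^2-r_0^2)\,\omega(r)+\int_{\gamma\cap U_r}(|z|^2-1)\,d\varphi .
\]
By \eqref{ode}, the last integral is the increase of $\psi$ along the edges of $\gamma\cap U_r$. This set consists of at most two pieces. The rising piece ends on $\partial B_r$ with $\psi$ equal to its tilt there. The falling piece starts on $\partial B_r$ with $\psi$ equal to $\pi$ minus its tilt. So the integral is at most $T(r)$. Together with \eqref{w1}, this gives
\begin{equation}\label{w2}
(r_0^2-1)\,\omega(r)\le2T(r).
\end{equation}

{\bf Step 3: the area inside $U_s$.}
Each of the at most five edges of $\Omega$ consists of at most two arcs on which $r$ is monotone. Let $r'$ be the largest radius on such an arc. By \eqref{clair} and \eqref{hdec},
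\[
|\vartheta(r)|\le\frac\pi2\,\frac{h(r')}{h(r)}\le\frac\pi2\,e^{-(r'^2-r^2)/4}
\]
on this arc, so $\int|\vartheta|\,d(r^2)\le2\pi$. Thus $\int T\,d(r^2)\le20\pi$, and \eqref{w2} gives
\[
2|\Omega\cap U_s|=\int_{r_0}^s\omega(r)\,d(r^2)\le\frac{40\pi}{r_0^2-1}.
\]
Adding \eqref{out}, we obtain $2|\Omega|\le43\pi/143<\pi/3$. This contradicts Lemma \ref{GB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix $\varrho>12$, and let $\mathcal V$ be the finite set of vertices in $B_\varrho\setminus B_{12}$. Write $\sum_{v\in\mathcal V}l(v)=l_1+l_2$, where $l_1$ comes from the grains whose closure meets $B_{12}$ and $l_2$ comes from the others. A grain with a lower corner is bounded, so $l_1\le5n_0$ by Proposition \ref{core} and Lemma \ref{GB}.

By Lemma \ref{far}, $l_2$ is the number of grains that contribute to it, and each of them has upper corners of total order $4$ at vertices of $\mathcal V$. Lemma \ref{vertex} gives
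\[
4l_2\le\sum_{v\in\mathcal V}u(v)\le2(l_1+l_2).
\]
Hence $l_2\le l_1$ and $\#\mathcal V\le l_1+l_2\le10n_0$. Since $\varrho$ is arbitrary, $\Gamma$ has at most $11n_0$ vertices.

It remains to count the edges without endpoints. Such an edge is a line through the origin, or a closed curve along which $\varphi$ is monotone. In the second case it surrounds the origin and encloses area $\pi$, by \eqref{ode}. So there is at most one edge of each kind. Thus $\Gamma$ has at most $66n_0+2$ edges, and at most twice as many grains.
\end{proof}

\subsection{The size of the grains}
From now on $\Gamma$ is weighted, with weights at most $\nu$. By Theorem \ref{main1} it is finite. The balance at the vertices provides each grain with a pressure.

\begin{lem}\label{press}
There is a function $P\ge0$ on $\R^2\setminus\Gamma$, constant on each grain and zero on the unbounded grains, such that
\begin{equation}\label{jump}
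P(\text{left side of }e)-P(\text{right side of }e)=\theta_ec_e
\end{equation}
for every oriented edge $e$. Moreover:
\begin{enumerate}
\item $P$ is non-increasing along outward rays and constant near the origin;
\item $\varphi$ varies by at most $2\pi$ along each curved edge, and $P(z)\le\nu N_0\,h(|z|)$ for $|z|\ge1$;
\item for every $L>0$, each subarc of an edge contained in $B_L$ has length at most $2L+2\pi L^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Orient the edges at a vertex $v$ away from $v$. Then $\sum\theta_ec_e=e^{-|v|^2/2}\,v\times\sum\theta_e\tau_e=0$ by \eqref{clair}. Since the plane is simply connected, \eqref{jump} defines $P$ up to a constant. All edges are radial near the origin and near infinity, so $P$ is constant in each of these two regions. We normalize $P=0$ near infinity.

A generic outward ray crosses only curved edges. It crosses each from the inner side, and $P$ drops by $\theta_ec_e>0$. This gives (1) and $P\ge0$. It also shows that the ray crosses each edge at most once. An edge crossed beyond a point $z$ with $|z|\ge1$ has $c_e\le h(|z|)$, and (2) follows.

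For (3), note that $(z\cdot\tau)'=1-k^2$. In $B_L$ we have $|k|\le L$, and $\int|k|\,ds\le2\pi L^2$ by \eqref{ode} and (2).
\end{proof}

We next describe truncated nets by finitely many real parameters. Fix $L>0$ and a finite graph $G$ with oriented and weighted arcs. Some nodes of degree one are marked as {\it ends} and numbered $a=1,\dots,n$. To each arc $i$ we assign a point $z_i$, an angle $\alpha_i$ and a real number $\ell_i$. Let $\gamma_i:\R\to\R^2$ be the unit speed solution of \eqref{shr} with $\gamma_i(0)=z_i$ and $\gamma_i'(0)=(\cos\alpha_i,\sin\alpha_i)$. It is real-analytic in all variables. The endpoints of the arc are $\gamma_i(0)$ and $\gamma_i(\ell_i)$, and the tangents leaving them are $\gamma_i'(0)$ and $-\gamma_i'(\ell_i)$.

Let $Z_G$ be the set of parameters $\xi=((z_i,\alpha_i,\ell_i)_i,(\varphi_a)_a)$ with the following two properties. At each node that is not an end, the endpoints coincide and the weighted tangents add up to zero. At the end $a$, the endpoint is $L(\cos\varphi_a,\sin\varphi_a)$. We allow $\ell_i\le0$, and we allow arcs to cross. Then $Z_G$ is a real-analytic set, and
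\[
F(\xi):=\sum_i\theta_i\int_0^{\ell_i}e^{-|\gamma_i(s)|^2/2}\,ds
\]
is a real-analytic function.

Let $\theta_a$ be the weight of the arc at the end $a$. Let $c_a$ be its constant \eqref{clair}, with the arc oriented toward that end. Equation \eqref{shr} says that $(e^{-|\gamma|^2/2}\gamma')'$ is the gradient of $e^{-|z|^2/2}$ at $\gamma$. So the variation of each integral in $F$ consists only of the boundary terms $e^{-|z|^2/2}\,\gamma_i'\cdot dz$, whatever the sign of $\ell_i$. These terms cancel at the nodes that are not ends. Along every $C^1$ path in $Z_G$ we therefore have
\begin{equation}\label{dF}
dF=\sum_{a=1}^n\theta_ac_a\,d\varphi_a .
\end{equation}
If $\partial B_L$ is transversal to $\Gamma$ and contains no vertex, then $\Gamma\cap B_L$ defines a graph $G$ and a point of $Z_G$. A closed edge is given one node of degree two.

We use two classical facts on semianalytic sets; see \cite{BM}. The {\it curve selection lemma} says that if $\xi_0$ lies in the closure of a semianalytic set $S$, then there is a real-analytic path $\xi(t)$ with $\xi(0)=\xi_0$ and $\xi(t)\in S$ for small $t>0$. The {\it \L{}ojasiewicz inequality} says that if $f$ and $g$ are real-analytic near a compact semianalytic set $K$, and $g=0$ on $K\cap\{f=0\}$, then $|g|^M\le C|f|$ on $K$ for some $M$ and $C$.

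\begin{prop}\label{radius}
There is $R_\nu$, depending only on $\nu$, such that all curved edges of $\Gamma$ lie in $B_{R_\nu}$.
\end{prop}

\begin{proof}
Suppose on the contrary that $\Gamma_j$ are weighted shrinking nets with weights at most $\nu$, and that $\Gamma_j$ has a curved edge which leaves $B_j$. We pass to subsequences without further mention.

{\bf Step 1: truncation.}
By Theorem \ref{main1}, we may label the vertices and edges so that each vertex converges or tends to infinity, and each $|c_e|$ converges. Choose $L\ge2$ larger than the norms of the finite limits of vertices, and such that $h(L)$ is less than every positive limit of the $|c_e|$. Then, for each fixed $L'>L$ and all large $j$, the annulus $\{L\le r\le L'\}$ contains no vertex. The net $\Gamma_j$ consists there of graphs over $r$ whose tilts tend to zero.

A subarc of a curved edge that lies in $B_L$ and has both endpoints on $\partial B_L$ is close to a diameter. So $\varphi$ varies by nearly $\pi$ along it. By Lemma \ref{press}(2) and (3), $\Gamma_j\cap B_L$ has a bounded number of arcs, of bounded length. We may thus assume that it defines a fixed graph $G$ and a convergent sequence in $Z_G$.

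Number the ends so that $\varphi_1<\dots<\varphi_n<\varphi_{n+1}:=\varphi_1+2\pi$. Call the arc of $\partial B_L$ between the ends $a$ and $a+1$ the {\it gap} $a$. Let $\omega_a:=\varphi_{a+1}-\varphi_a$ be its angular length and $P_a$ its pressure.

Since $\Gamma_j$ has a curved edge outside $B_L$, the pressure is positive somewhere on $\partial B_L$. A grain with positive pressure is bounded, so its area is at most $\pi$. As $L'$ is arbitrary, this shows that $n\ge2$, and that the gaps with positive pressure have $\omega_a\to0$. By Lemma \ref{press}(2), all $P_a$ tend to zero. We may assume that $I:=\{a:P_a>0\}$ does not depend on $j$, and that $P_1=\max_aP_a>0$. By \eqref{jump},
\begin{equation}\label{Pa}
P_a-P_{a-1}=\theta_ac_a\qquad(\text{indices modulo }n).
\end{equation}

{\bf Step 2: the pressure is exponentially small.}
Let $\Omega$ be the grain containing the gap $1$, and let $U$ be the component of $\Omega\setminus B_L$ adjacent to this gap. By Lemma \ref{press}(1), $P_1$ is the largest pressure outside $B_L$. Hence $U$ lies on the inner side of each of its curved edges. Every point of $U$ can therefore be moved radially inward to $\partial B_L$ within $U$. Since $U$ is connected, it arrives in the gap $1$. So $U$ is simply connected and lies in a sector of angle $\omega_1$.

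The tilts $\vartheta$, $\tilde\vartheta$ at the ends of the gap are non-negative. The computation in Lemma \ref{GB}, now for a region outside the circle, gives
\[
2|U|+(L^2-1)\omega_1+\vartheta+\tilde\vartheta=(3-m(U))\frac\pi3 .
\]
The left-hand side is positive, so it is at least $\pi/3$. Since $\omega_1$, $\vartheta$ and $\tilde\vartheta$ tend to zero, $2|U|\ge1/2$ for large $j$. The supremum $r_1$ of the radius on $U$ then satisfies $\omega_1r_1^2\ge1/2$. By Lemma \ref{press}(2),
\begin{equation}\label{expsmall}
0<P_1\le\nu N_0\,h(r_1)\le C\exp\Big(-\frac1{8\omega_1}\Big),
\end{equation}
where $C$ does not depend on $j$.

{\bf Step 3: a polynomial lower bound.}
Add the numbers $P_a$ to the variables $\xi$, and let $Z$ be the real-analytic set defined by the equations of $Z_G$ and \eqref{Pa}. By \eqref{dF} and summation by parts,
\begin{equation}\label{dF2}
dF=-\sum_aP_a\,d\omega_a
\end{equation}
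along $C^1$ paths in $Z$. Consider the semianalytic set
\[
S:=\{\xi\in Z:\ P_a=0\text{ for }a\notin I,\quad 0<P_a\le P_1\text{ and }\omega_a>0\text{ for }a\in I\}.
\]
The nets $\Gamma_j$ define points of $S$. They converge to a point $\xi_0$ at which all $P_a$ vanish, and at which $\omega_a=0$ for $a\in I$. Put $F_0:=F(\xi_0)$. We claim that $\xi_0$ has a neighborhood $O$ such that
\begin{align}
F&=F_0&&\text{on }O\cap Z\cap\{P_a=0\text{ for all }a\},\label{cl1}\\
F_0-F&\ge P_1\omega_1^2&&\text{on }O\cap S.\label{cl2}
\end{align}

If \eqref{cl1} failed in every neighborhood, curve selection would give a path in $Z$ from $\xi_0$ on which all $P_a$ vanish and $F$ is not constant. This contradicts \eqref{dF2}.

If \eqref{cl2} failed in every neighborhood, there would be a real-analytic path $\xi(t)$ from $\xi_0$ which lies in $S$ and violates \eqref{cl2} for $t>0$. For $a\in I$, the function $\omega_a(t)$ is analytic, vanishes at $t=0$ and is positive for $t>0$. So it is increasing for small $t$. Let $d_1$ and $d_2$ be the orders of vanishing of $P_1(t)$ and $\omega_1(t)$. By \eqref{dF2},
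\[
F_0-F(\xi(t))\ge\int_0^tP_1\,\omega_1'\,ds=\Big(\frac{d_2}{d_1+d_2}+o(1)\Big)P_1(t)\,\omega_1(t).
\]
This exceeds $P_1\omega_1^2$ for small $t$, which is a contradiction. The claim is proved.

Now let $\xi_1\in O\cap\overline S$ be any point with $P_1=0$. All $P_a$ vanish at $\xi_1$, so $F(\xi_1)=F_0$ by \eqref{cl1}. Take a real-analytic path from $\xi_1$ into $S$. Along it, $P_1(t)$ is increasing for small $t$ and the derivatives $\omega_a'$ are bounded. So \eqref{cl2} and \eqref{dF2} give
\[
P_1(t)\,\omega_1(t)^2\le F_0-F(\xi(t))\le C\,t\,P_1(t).
\]
Dividing by $P_1(t)$ and letting $t\to0$, we find that $\omega_1=0$ at $\xi_1$.

Let $K$ be the intersection of $\overline S$ with a closed ball in $O$ centered at $\xi_0$. We have shown that $\omega_1=0$ on $K\cap\{P_1=0\}$. By the \L{}ojasiewicz inequality, $\omega_1^M\le CP_1$ on $K$ for some $M$ and $C$. Since $\omega_1\to0$ along our sequence, this contradicts \eqref{expsmall}.
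\end{proof}

\section{Proof of main theorems}\label{Pr}

Theorem \ref{main1} was proved in Section \ref{Large}. We now prove the other three.

\begin{proof}[Proof of Theorem \ref{main2}]
Claim (1) follows from Proposition \ref{radius}, since every vertex other than the origin is an endpoint of a curved edge by (O1).

Put $L:=R_\nu+1$. Outside $B_{R_\nu}$ each net consists of radial half-lines, so it is determined by its part in $B_L$. By Theorem \ref{main1}, these parts define only finitely many weighted graphs $G$. Fix one of them. Let $X\subset Z_G$ be the set of parameters, with all angles in $[0,2\pi]$, that describe a weighted shrinking net with graph $G$. By Lemma \ref{press}(3), $X$ is contained in a bounded box.

Within this box, $X$ is defined by the following conditions. The lengths are positive, the angles at the vertices are 60 or 120 degrees, and all $c_a$ vanish. The arcs are embedded, meet only at common nodes, and lie in $U_L$ except for the ends. These conditions are built from real-analytic equations and inequalities by finitely many logical operations, with quantifiers over bounded intervals. Bounded subanalytic sets are closed under projections, finite unions and differences, so $X$ is subanalytic \cite{BM}.

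Consequently $X$ has finitely many connected components, and any two points of a component are joined by a continuous piecewise analytic path. This proves (2). Since all $c_a$ vanish, \eqref{dF} shows that $F$ is constant along such a path. The contribution of the half-lines outside $B_L$ to $\Theta$ depends only on $G$. So $\Theta$ is constant on each component, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $\Gamma$ is a weighted shrinking net, then $\sqrt{-2t}\,\Gamma$ is a Brakke flow. Its Gaussian density at a point of an edge $e$ at time $-1/2$ is $\theta_e$. The Gaussian integrals centered at this point tend to $\Theta(\Gamma)$ as $t\to-\infty$. Huisken's monotonicity formula \cite{Hui,Ton} gives $\theta_e\le\Theta(\Gamma)$. So $\mathcal D\cap[0,\Lambda]$ is finite by Theorem \ref{main2}(3).

A tangent flow is self-similar for $t<0$, and its slice $V$ at $t=-1/2$ has generalized mean curvature $-z^\perp$; see \cite{Ton,Wh}. By \cite[Theorems 2.2 and 2.4]{KT2} and self-similarity, $V$ has the following form near each point $z$ of its support. It is a finite sum of $W^{2,2}$ graphs with unit multiplicity that start at $z$. Their unit tangents at $z$ add up to zero and differ by multiples of 60 degrees.

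Two such graphs have the same second derivative almost everywhere on the set where they coincide. So the curvature vector of each graph agrees almost everywhere with the generalized mean curvature of $V$. Each graph therefore solves \eqref{shr}. It is smooth, and two graphs with the same tangent at $z$ coincide.

If only two directions occur at $z$, they are opposite and have the same multiplicity, and the two arcs form one smooth arc. Otherwise the balance of the tangents excludes an angle of 180 degrees or more between consecutive directions. Thus $V$ is a weighted shrinking net $\Gamma$, and Theorem \ref{main1} applies.

The Gaussian density of $\{V_t\}$ at the center of the blow-up is $\Theta(\Gamma)\in\mathcal D$. It is upper semicontinuous, hence bounded on compact sets, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
By \cite[Lemma 6.1]{KT2}, the tangent flow has the regularity used in the previous proof. So it is given by a weighted shrinking net $\Gamma$. By the monotonicity formula (see \cite{MNPS}), there are times $t_j\uparrow T$ such that the networks
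\[
\Sigma_j:=\frac{\Gamma_{t_j}-z_0}{\sqrt{2(T-t_j)}}
\]
converge to $\Gamma$ as measures and have curvature bounded in $L^2_{loc}$.

By the von Neumann--Mullins law, the area of each grain enclosed by $\Gamma_t$ changes at a constant rate which is an integer multiple of $\pi/3$. Since this area is positive until time $T$, every grain enclosed by $\Sigma_j$ has area at least $\pi/6$ for large $j$.

{\bf Step 1: convergence along the edges.}
Let $z\in\Gamma$. If $\rho$ is small and $j$ is large, the total curvature of $\Sigma_j$ in the disc $B_\rho(z)$ is $O(\sqrt\rho)$ by the Cauchy--Schwarz inequality. Given a unit vector $w$, we can follow $\Sigma_j$ in this disc, choosing at each junction an edge within 60 degrees of $w$. The resulting path stays within 70 degrees of $w$.

Suppose that $z$ is not a vertex and that junctions of $\Sigma_j$ converge to $z$. Take $w$ normal to $\Gamma$ at $z$. The paths from these junctions converge to a curve in $\Gamma$ that is transversal to $\Gamma$, which is absurd. So $\Sigma_j$ has no junction near a compact part of an edge $e$ for large $j$. By the curvature bound, it consists there of $\theta_e$ disjoint graphs that converge to $e$ in $C^1$.

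{\bf Step 2: bounded edges have weight $1$.}
Suppose that a bounded edge $e$ has $\theta_e\ge2$. Two adjacent graphs over $e$ bound a thin strip, which lies in a grain $\Omega_j$ of $\Sigma_j$. If $e$ is closed, then $\Omega_j$ is an annulus whose area tends to zero, which is impossible.

Otherwise, let $v$ be an endpoint of $e$, and let $U$ be the component of $\Omega_j$ in the open disc of small radius $\rho$ around $v$ that is adjacent to the strip. Its edges have small total curvature and cross the circle almost orthogonally. By the Gauss--Bonnet theorem, as in Step 2 of the proof of Lemma \ref{thin}, either $U$ has only one arc on the circle, or it has two arcs and no corner.

In the second case, $\partial U$ contains an almost straight arc $\beta$ without junctions that crosses the disc and passes near $v$. Since $v$ is a vertex, some edge of $\Gamma$ at $v$ makes an angle of about 60 degrees with $\beta$. Start on $\Sigma_j$ close to this edge, at distance $\rho/10$ from $v$. Follow the path of Step 1, with $w$ the normal of $\beta$ that points toward $\beta$. The path meets $\beta$ inside the disc, which is impossible because $\beta$ contains no junction.

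So the strip is closed off at both endpoints of $e$. Hence $|\Omega_j|\le2\pi\rho^2+o(1)$, which is a contradiction for small $\rho$.

{\bf Step 3: conclusion.}
Suppose that $\Gamma$ is not a cone. Then it has a curved edge, and $P>0$ near the origin by Lemma \ref{press}. An unbounded edge is radial and has $P=0$ on both sides, so its closure avoids the origin. It is therefore a half-line that leaves a vertex $v\ne0$ in the outward direction. The other edges at $v$ are bounded and have weight $1$. The balance at $v$ bounds the weight of the half-line by $1+2\cos(\pi/3)=2$. The last claim follows from Theorem \ref{main2} with $\nu=2$.
\end{proof}

\section{Concluding remarks}\label{Final}

\subsection{Flows with fixed boundary}
The proof of Theorem \ref{main3} uses only the regularity of tangent flows from \cite{KT2}. By \cite[Section 7.1]{KT2}, this regularity also holds at interior points of the flows with fixed boundary constructed by Stuvard and Tonegawa \cite{ST}. Theorem \ref{main3} therefore holds at those points.

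\subsection{Isolated shrinkers and the size of the constants}
Theorem \ref{main2} reduces the finiteness of regular shrinkers up to rotation to a question of rigidity. If there are infinitely many, then some deformation class contains a path that is not a path of rotations. We do not know how to exclude this. The constant $N_0$ can be computed from the proof, but it is far larger than the known examples suggest. The proof of Proposition \ref{radius} is by contradiction and gives no value for $R_\nu$. Good explicit bounds for both would confine a complete classification to a manageable set of graphs and a compact range of parameters.

\subsection{The higher dimensional case}
Theorem \ref{main1} has no analogue for surfaces, even without junctions. There are embedded self-shrinkers in $\R^3$ of arbitrarily large genus \cite{KKM}.

\subsection{Further regularity}
Our results concern the shapes of the singularities. They do not say for how long a junction of 60 degrees, or an edge of higher multiplicity, can persist in a Brakke flow. The conjecture of Kim and Tonegawa on this point is not decided here.

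\end{document}
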